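# A central limit theorem for all order statistics and all eigenvalues at once

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimension $d\gg n$, a normalized sum of $n$ independent vectors cannot in general be coupled closely with its Gaussian counterpart in the sup norm. We prove that it can once the coordinates are sorted. With four moments of the sup norm and arbitrary covariance, all $d$ order statistics can be matched simultaneously within $n^{-1/5}\operatorname{polylog}(dn)$. For sums of Hermitian matrices with three moments, all eigenvalues can be matched within $n^{-1/7}\operatorname{polylog}(dn)$. For Gaussian and Gaussian-subordinated vectors with covariance discrepancy $\Delta$, the rate is $\Delta^{2/5}$ up to logarithms. All three exponents are optimal.

## 1. Introduction

Let $V$ be either the space of Hermitian $d\times d$ matrices (the *matrix case*) or its subspace $\mathbb R^d$ of diagonal matrices (the *vector case*). Write $\|\cdot\|$ for the operator norm and $\lambda_1(w)\le\dots\le\lambda_d(w)$ for the eigenvalues of $w\in V$. For vectors these are the sup norm and the order statistics. In both cases the $\lambda_k$ are min-max statistics. We study

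$$\mathcal W(X,G)=\inf_{\text{couplings}}\mathbb E\max_{k\le d}|\lambda_k(X)-\lambda_k(G)|.$$

By Kantorovich duality, $\mathcal W(X,G)$ is the supremum of $|\mathbb Eg(\lambda(X))-\mathbb Eg(\lambda(G))|$ over all $g$ that are 1-Lipschitz in the sup norm. It therefore controls every Lipschitz statistic invariant under permutations or, in the matrix case, unitary conjugation. For real random variables, $W_1$ is the usual Wasserstein distance. The letters $C,c$ denote positive absolute constants.

### Previous results

**Maxima.** Chatterjee [Ch], Chernozhukov, Chetverikov and Kato [CCK], and Koike [Ko] proved comparison theorems for the maximum with logarithmic dependence on $d$. The rectangle CLT under arbitrary covariance was recently improved in [GZ, LM, CCKK]. In particular, [CCKK] obtains the optimal rate $n^{-1/2+1/q}$, up to logarithms, under $q$ moments of the sup norm.

**Other ranks.** Peccati and Turchi [PT] extended the comparison theory to min-max statistics. Let $Y,Z$ be Gaussian vectors with equal means, and put $\gamma=\max_{i,j}|\mathbb E(Y_i-Y_j)^2-\mathbb E(Z_i-Z_j)^2|$. They proved

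$$|\mathbb E\lambda_k(Y)-\mathbb E\lambda_k(Z)|\le\sqrt\gamma\Big(\sqrt{2\log\tbinom dk}+\sqrt{\log k}\Big).\tag{1}$$

For the median this is of order $\sqrt{\gamma d}$. The results of [Kz, D+] concern the $k$ largest coordinates and deteriorate as $k$ grows.

**Couplings.** Under sup-norm moment assumptions, couplings of the unsorted vectors cost a power of $d$; see [CMU]. This is unavoidable. If the summands are randomly signed random columns of a Hadamard matrix, then $X$ takes at most $(2d)^n$ values, while $G\sim N(0,I_d)$. For $d\ge Cn\log(2n)$, every coupling has $\|X-G\|>1$ with probability at least $1/2$.

**Eigenvalues.** Let $X=A+\sum_iX_i$ with $A$ deterministic and the $X_i$ independent and centered. Let $G$ be Gaussian with the same mean and covariance, and put

$$\sigma^2=\|\mathbb E(X-A)^2\|,\qquad \sigma_*^2=\sup_{|u|=|v|=1}\mathbb E|\langle u,(X-A)v\rangle|^2 .$$

When $\|X_i\|\le R$, Brailovskaya and van Handel [BvH, Theorem 2.6] bound the expected Hausdorff distance between the two spectra by

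$$C\big(\sigma_*\log^{1/2}(2d)+R^{1/3}\sigma^{2/3}\log^{2/3}(2d)+R\log(2d)\big).\tag{2}$$

They also compare the mean spectral distributions. See [T2, T3] for other proofs and refinements at the edge. Hausdorff distance does not match eigenvalues by rank. Moreover, the $\sigma_*$ term hides the fluctuations, a limitation raised in [BvH, Remark 1.1].

### New results

Part (a) of each of Theorems 1–3 concerns the whole spectrum, and is the main contribution. Part (b) gives a faster rate for one *rank statistic of size $J$*. By this we mean the $r$-th smallest of $J$ numbers of the form $\pm\lambda_{k_j}(w_{I_j})+c_j$, where the $w_{I_j}$ are principal submatrices of $w$. Examples are $\lambda_k(w)$, $\|w\|$, $\max_k|\lambda_k(w)-c_k|$, and the min-max statistic of an array studied in [PT]. Below, $T$ is any rank statistic of size $J$, and $\ell_J=\log(2dJ)$.

**Theorem 1 (finite moments).** Let $X=A+n^{-1/2}\sum_{i\le n}\xi_i$, where the $\xi_i\in V$ are independent and centered with $n^{-1}\sum_i\mathbb E\|\xi_i\|^q\le B^q$. Assume $2<q\le4$ in the vector case and $2<q\le3$ in the matrix case. Let $G$ be Gaussian with the mean and covariance of $X$.

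(a) If $\ell=\log(2dn)$ and $\|A\|\le B\sqrt\ell$, then
$$\mathcal W(X,G)\le CB\,\ell^{13/10}\,n^{-(q-2)/(3q-2)}.$$

(b) For every $A$, $\ W_1(T(X),T(G))\le CB\,\ell_J^{1-1/q}\,n^{-1/2+1/q}$.

**Theorem 2 (bounded summands).** Take $X,G,R,\sigma$ as in (2), with $\sigma>0$.

(a) With $L=\|A\|+\sigma+R$ and $\ell=\log(2dL^3/(R\sigma^2))$,
$$\mathcal W(X,G)\le C\big(\ell^{15/14}(R\sigma^2)^{2/7}L^{1/7}+R\ell\big).$$

(b) $W_1(T(X),T(G))\le C\big(R^{1/3}\sigma^{2/3}\ell_J^{2/3}+R\ell_J\big)$.

(c) Under every coupling, $\mathbb E\max_k|\lambda_k(X)-\lambda_k(G)|$ is at most (2).

So the bound (2) holds rank by rank, and the $\sigma_*$ term disappears when laws are compared.

A centered vector $F$ has *Stein kernel* $\tau$, a random matrix, if $\mathbb EF_j\varphi(F)=\sum_k\mathbb E\tau_{jk}\partial_k\varphi(F)$ for all smooth bounded Lipschitz $\varphi$. For Gaussian $F$ one can take the covariance. For the Gaussian-subordinated vectors of [Ko, PT], with entries in $\mathbb D^{1,2}$, one can take $\tau_{jk}=\langle DF_k,-DL^{-1}F_j\rangle$ in Malliavin notation [NP].

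**Theorem 3 (Gaussian-subordinated vectors).** Let $X=A+F$ and $G\sim N(A,\Sigma)$, where $F$ has a Stein kernel with $\mathbb E\max_{j,k}|\tau_{jk}-\Sigma_{jk}|\le\Delta$ for some $\Delta>0$.

(a) If $\|A\|$, $\max_j\Sigma_{jj}$ and $\Delta$ are at most 1, then $\mathcal W(X,G)\le C\Delta^{2/5}\log^{11/10}(2d/\Delta)$.

(b) $W_1(T(X),T(G))\le C\sqrt{\Delta\ell_J}$.

(c) The right side of (1) can be replaced by $C\sqrt{\gamma\log(2d)}$ for every $k$.

**Theorem 4 (optimality).**

(a) For all $q>2$ and $n\ge3$ there are i.i.d. centered vectors in dimension $d\le n$ with $\mathbb E\|\xi_i\|^q\le2^q$ such that, with $A=0$, $\mathcal W(X,G)\ge c_q\,n^{-(q-2)/(3q-2)}$.

(b) For every power of two $d\ge4$ there are centered Gaussian vectors $X,G$ with variances at most 2, covariances differing entrywise by at most $\Delta=d^{-5/2}$, and $\mathcal W(X,G)\ge c\Delta^{2/5}$.

The exponents of $n$ and $\Delta$ in Theorems 1(a) and 3(a) are therefore exact. We do not determine the optimal exponent for $q>4$ (for matrices, $q>3$), nor the optimal logarithms.

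**Consequences.** For every permutation-invariant Borel set $\mathcal S\subset\mathbb R^d$ and every $\eta>0$, Markov's inequality gives

$$\mathbb P(X\in\mathcal S)\le\mathbb P(\operatorname{dist}_\infty(G,\mathcal S)\le\eta)+\mathcal W(X,G)/\eta,$$

and the same holds with $X$ and $G$ exchanged. No convexity is needed. Thus $\mathcal S$ may be defined through medians, trimmed means, higher criticism, or the number of Benjamini–Hochberg rejections. For $q=4$ and fixed $B$, we have $\mathcal W\to0$ whenever $\log d=o(n^{2/13})$.

**Method.** We evaluate a smoothed eigenvalue counting function at $m$ independent random points. These $m$ numbers approximately determine the whole spectrum, and their joint law is a product measure depending analytically on the matrix. Averaging over this law smooths every Lipschitz spectral function. Each further derivative costs about $\sqrt m$, and $m$ depends only logarithmically on $d$.

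In Sections 2–4 we work at unit scale and fix an integer $p\ge6$ with $2d\le e^p$.

## 2. Analytic soft quantiles

### Two norms on power series

We consider polynomials on $V$, or on $V\oplus V$ viewed as block-diagonal matrices. A real linear form is $l(x)=\operatorname{tr}(Bx)$ with $B$ in the same space, and its dual norm $\|l\|_*$ is the trace norm of $B$. A *state* is a positive semidefinite matrix $\nu$ of trace one. For complex $x$ put

$$|x|_\nu^2=\tfrac12\operatorname{tr}\nu(xx^*+x^*x)\le\|x\|^2 .$$

Let $P$ be a homogeneous polynomial of degree $r$. For $r=0$ both norms below are the absolute value.

- $|P|_\flat$ is the infimum of $\sum_j\prod_{k\le r}\|l_{jk}\|_*$ over all representations $P=\sum_j\prod_{k\le r}l_{jk}$ by linear forms.
- $|P|_\sharp=|P|_\flat$ for $r=1$. For $r\ge2$, $|P|_\sharp$ is the least $a$ such that, for some state $\nu$, $|P(x)|\le a\|x\|^{r-2}|x|_\nu^2$ for all complex $x$ in the complexified space.

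Both are submultiplicative norms. For $\sharp$, this follows by taking convex combinations of states and using $|l(x)|\le\|l\|_*|x|_\nu$ with $\nu=|B|/\operatorname{tr}|B|$.

Hence the series $\phi=\sum_r\phi_r$, with $\phi_r$ homogeneous of degree $r$, form a commutative Banach algebra under $\|\phi\|_\rho=\sum_r\rho^r|\phi_r|$. Unless stated otherwise, **we use $\flat$ in the vector case and $\sharp$ in the matrix case.** If $\phi$ has no terms of degree below $k$, then $\|\phi\|_\rho\le(\rho/\rho')^k\|\phi\|_{\rho'}$ for $\rho\le\rho'$.

If $P$ has degree $r$ on $V$, then on $V\oplus V$

$$P(x+h),\ \ P(x)\ \text{ and }\ DP(x)[h]\ \text{ each have $\sharp$-norm at most }2^r|P|_\sharp.\tag{3}$$

Indeed, for complex $|\theta|\le1$ we have $\|x+\theta h\|\le2\|x\oplus h\|$ and $|x+\theta h|_\nu\le2|x\oplus h|_{(\nu\oplus\nu)/2}$. Cauchy's estimate in $\theta$ handles the derivative.

### The kernel

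Let $\omega(s)=c_p(1+s^2/p^2)^{-p}$ be a probability density, with distribution function $\Omega$. Then $|\omega'|\le\omega$, and so $c_p\le1/2$. Since $\omega(s)\le\frac12(p/|s|)^{2p}$,

$$\Omega(-3p)\le9^{-p},\qquad\int|s|^p\omega(s)\,ds\le3p^p.\tag{4}$$

Define

$$N_w(s)=\operatorname{tr}\Omega(s-w),\qquad\tilde\lambda_k(w)=N_w^{-1}(k-\tfrac12).$$

The function $N_w$ is an increasing diffeomorphism from $\mathbb R$ to $(0,d)$, and $|N_w''|\le N_w'$. Since $d9^{-p}<1/2$, (4) gives $N_w(\lambda_k-3p)<k-\frac12<N_w(\lambda_k+3p)$. Therefore

$$|\tilde\lambda_k(w)-\lambda_k(w)|\le3p.\tag{5}$$

Kernel quantiles are classical [Na], and a logistic version is used for comparison arguments in [OS]. We need estimates of all orders that remain uniform inside spectral gaps.

**Lemma 5.** Fix $w\in V$, and let $Q(s,x)=N_{w+x}^{-1}(N_w(s))$ and $\rho_0=1/200$. For every $s$, the functions $Q(s,\cdot)$ and $\partial_sQ(s,\cdot)$ are given on $\|x\|\le\rho_0$ by power series satisfying

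$$\|Q(s,\cdot)-s\|_{\rho_0}\le2\rho_0,\qquad\|\partial_sQ(s,\cdot)\|_{\rho_0}\le2 .$$

*Proof.* Put $v=s-w$ and $\Theta=(1+v^2/p^2)^{-p}$, so that $N_w'(s)=c_p\operatorname{tr}\Theta$. For $z\in V$ with $\|z\|<1/2$,

$$\operatorname{tr}\Omega(v+z)-\operatorname{tr}\Omega(v)=c_p\int_0^1\operatorname{tr}\Big[z\Big(1+\frac{i(v+tz)}p\Big)^{-p}\Big(1-\frac{i(v+tz)}p\Big)^{-p}\Big]dt .$$

Expand the $2p$ resolvents in Neumann series. The part of degree $r$ in $z$ has at most $(2p)^{r-1}$ terms, each with a coefficient of modulus at most $c_pp^{1-r}$.

Now set $z=uI-x$, which splits each term into $2^r$ terms. A term containing $k\ge1$ copies of $x$ has the form $\pm u^{r-k}\operatorname{tr}(xB_1\cdots xB_k)$. The $B_j$ are products of the contractions $(1\pm iv/p)^{-1}$, with at least $2p$ factors in total. So $B_j=C_j\Theta^{\theta_j}$, where $\theta_j\ge0$, $\sum_j\theta_j=1$, and the $C_j$ are contractions commuting with $\Theta$.

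For $k\ge2$ we claim that

$$\Big|\operatorname{tr}\prod_{j\le k}xC_j\Theta^{\theta_j}\Big|\le\|x\|^{k-2}\,\tfrac12\operatorname{tr}\Theta(xx^*+x^*x).\tag{6}$$

The argument follows the idea of [BvH, Proposition 5.1]. Allow the $\theta_j$ to be complex. By the three-lines theorem, the supremum of the left side over $\operatorname{Im}\theta$ is log-convex in $\operatorname{Re}\theta$. We may therefore take $\operatorname{Re}\theta$ to be a vertex of the simplex. There, Cauchy–Schwarz gives the bound $\|x\|^{k-2}\|\Theta^{1/2}x\|_{HS}\|x\Theta^{1/2}\|_{HS}$, which proves (6).

Terms with $k\le1$ have norm at most $\operatorname{tr}\Theta$ directly. In the vector case each term is $\sum_ib_ix_i^k$ with $|b_i|\le\Theta_{ii}$, so its real part has $\flat$-norm at most $\operatorname{tr}\Theta$. In both cases we obtain

$$\frac{N_{w+x}(s+u)-N_w(s)}{N_w'(s)}=u-l(x)+\sum_{j+k\ge2}u^jP_{jk}(x),$$

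where $\|l\|_*\le1$, $P_{jk}$ has degree $k$, and $\sum_{j+k=r}|P_{jk}|\le4^r$.

The map $\phi\mapsto l-\sum\phi^jP_{jk}$ is a contraction of the ball $\|\phi\|_{\rho_0}\le2\rho_0$, because

$$\sum_{r\ge2}(8\rho_0)^r\le\rho_0,\qquad 4\sum_{r\ge2}r(8\rho_0)^{r-1}\le\tfrac12 .$$

Its fixed point solves $N_{w+x}(s+\phi(x))=N_w(s)$, so it equals $Q-s$. Finally, $\partial_sQ=N_w'(s)/N_{w+x}'(Q)=(1+\sum j\phi^{j-1}P_{jk})^{-1}$, which has norm at most 2. ∎

In dimension one, the same Neumann expansion shows that the Taylor series of $\omega$ represents it within radius $1/2$, and that

$$|\omega^{(r)}(s)|/r!\le2^r\omega(s).\tag{7}$$

## 3. Smoothing every Lipschitz spectral function

**Definition.** Let $0<\rho\le1$. A 1-Lipschitz function $f:V\to\mathbb R$ is *$\rho$-regular* if there is a function $\Psi(w,h)$ with the following property. For every $w$, the functions

$$h\mapsto\Psi(w,h)\qquad\text{and}\qquad\mathcal E(x,h)=f(w+x+h)-\Psi(w+x,h)$$

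are given by power series on the open balls of radius $\rho$, and their homogeneous parts satisfy

$$|\Psi_r|_\flat\le\rho^{1-r},\qquad|\mathcal E_r|_\sharp\le\rho^{2-r}\qquad(r\ge2).$$

In the vector case we require $\Psi(w,h)=f(w+h)$, so that $\mathcal E=0$.

A $\rho$-regular function is analytic, has bounded derivatives of each positive order, and is $\rho'$-regular for every $\rho'\le\rho$. Put $\rho_1=\rho_0/4$.

**Theorem 6.**

(a) Let $T$ be a rank statistic of size $J\le e^p$, and let $g:\mathbb R\to\mathbb R$ be 1-Lipschitz. There is $f$ such that $f/C$ is $\rho_1$-regular and $|f-g\circ T|\le Cp$.

(b) Let $K\ge1$ be an integer with $K^2\le e^p$, and put $\rho=\rho_1/(p\sqrt K)$. Let $g:\mathbb R^d\to\mathbb R$ be 1-Lipschitz in the sup norm. There is $f$ such that $f/C$ is $\rho$-regular and
$$|f(w)-g(\lambda(w))|\le Cp+(\|w\|-K)_+ .$$

### Proof of (a)

Replace each inner eigenvalue in $T$, and the outer order statistic, by its soft version. By (5), the resulting function $\tilde T$ satisfies $|\tilde T-T|\le6p$.

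Since $\tilde\lambda_k(w+x)=Q(\tilde\lambda_k(w),x)$, Lemma 5 shows that the increment of each inner function has norm at most $\rho_0$ at radius $\rho_0/2$. Here we use that composing with $x\mapsto x_I$ increases neither norm. Substitute these increments into the $\flat$-series of the outer soft quantile. This gives

$$\|\tilde T(w+\cdot)-\tilde T(w)\|_{\rho_0/2}\le2\rho_0 .$$

Let $f=(g*\omega)\circ\tilde T$. By (4), $|f-g\circ T|\le Cp$. By (7), the $r$-th Taylor coefficient of $g*\omega$ has modulus at most $2^{r-1}$ for $r\ge1$. Thus $\|f(w+\cdot)-f(w)\|_{\rho_0/2}\le1$. This settles the vector case. In the matrix case take $\Psi(w,h)=f(w)+Df(w)[h]$ and apply (3). ∎

### Proof of (b)

**Step 1: sampling and decoding.** For integers $|b|\le pK$, let $S_b$ be independent with densities $\omega_b(s)=\omega(s-b/p)$. There are $m=2pK+1\le3pK\le e^p$ of them.

For $y\in\mathbb R^m$, let $y^{-K}\le\dots\le y^K$ be its entries of ranks $1,p+1,2p+1,\dots,m$. With $\chi(u)=\min(1,u_+)$, define for almost every $y$

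$$\hat\lambda_k(y)=-K+\sum_{j=-K}^{K-1}\chi\Big(\frac{k-\frac12-y^j}{y^{j+1}-y^j}\Big),\qquad H(y)=g(\hat\lambda(y)).$$

The function $H$ is bounded and does not depend on $w$. Put

$$H_w(s)=H\big((N_w(s_b))_b\big),\qquad f(w)=\mathbb EH_w(S).$$

Let $Z=\max_b|S_b-b/p|$. Then $|S^j-j|\le Z$, and $\mathbb EZ\le Cp$ by (4). Evaluate $\hat\lambda_k$ at $(N_w(S_b))_b$. If $\tilde\lambda_k(w)\in[S^j,S^{j+1}]$, then $\hat\lambda_k\in[j,j+1]$. If $\tilde\lambda_k(w)$ lies below $S^{-K}$ or above $S^K$, then $\hat\lambda_k$ equals $-K$ or $K$ respectively. So $\hat\lambda_k$ is within $1+Z$ of the projection of $\tilde\lambda_k(w)$ onto $[-K,K]$. With (5), this proves the claimed accuracy of $f$.

Next we show that, uniformly in $w$,

$$\mathbb E\Big(\sum_b|\partial_bH_w(S)|\Big)^2\le C.\tag{8}$$

Let $\kappa(s)=\min_j(s^{j+1}-s^j)$. From $|N_w''|\le N_w'$ we get

$$N_w(s^{j+1})-N_w(s^j)\ge(1-e^{-\kappa})\max\{N_w'(s^j),N_w'(s^{j+1})\}.$$

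At most one summand of $\hat\lambda_k$ lies strictly between 0 and 1, and sorting is 1-Lipschitz in the sup norm. So on $\{\kappa>0\}$ each $\hat\lambda_k$, as a function of $s$, has local Lipschitz constant at most $(1-e^{-\kappa})^{-1}\le1+1/\kappa$ in the sup norm. The same then holds for $H_w$. Hence $\sum_b|\partial_bH_w|\le1+1/\kappa$ almost everywhere.

If $\kappa(S)\le u$, then some interval $[S_a,S_a+u]$ contains $p$ other sample points. By unimodality, $\sum_b\omega_b\le p+c_p\le2p$. Thus

$$\mathbb P(\kappa(S)\le u)\le m\frac{(2pu)^p}{p!}\le(2e^2u)^p,$$

which proves (8).

On any coordinate line whose fixed coordinates are distinct, $\kappa$ is bounded away from zero. So $H_w$ is bounded and Lipschitz on almost every coordinate line, and we may integrate by parts.

**Step 2: a product estimate.** Let $\mathcal A$ be any of our power series algebras. Call a family $U=(U_b)$ of maps $\mathbb R\to\mathcal A$ *admissible* if their coefficients are $C^1$ and

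$$\|U_b(s)\|\le C_0\rho\,\omega_b(s),\qquad\|U_b'(s)\|\le C_0\rho\,\omega_b(s),$$

where $C_0=8/\rho_0$. Derivatives and integrals are taken coefficientwise. Define

$$\mathcal M(U)=\int_{\mathbb R^m}H_w(s)\prod_b\big(\omega_b(s_b)+U_b'(s_b)\big)\,ds\in\mathcal A .$$

We claim that for admissible $U,\tilde U$,

$$\|U_b-\tilde U_b\|\le\eta\,\omega_b\ \text{ for all }b\quad\Longrightarrow\quad\|\mathcal M(U)-\mathcal M(\tilde U)\|\le C\eta.\tag{9}$$

By discarding terms above a given degree and then letting that degree grow, we may assume that $\mathcal A$ is finite-dimensional.

Let $U^\theta=\tilde U+\theta(U-\tilde U)$ for $0\le\theta\le1$. Put

$$Z_b=\frac{(U_b^\theta)'(S_b)}{\omega_b(S_b)},\qquad Y_b=\frac{(U_b-\tilde U_b)(S_b)}{\omega_b(S_b)}.$$

The $Z_b$ are independent and have norm at most $C_0\rho$. They are centered because $U_b^\theta$ vanishes at $\pm\infty$. Differentiate in $\theta$, and integrate the $a$-th term by parts in $s_a$:

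$$\frac d{d\theta}\mathcal M(U^\theta)=-\mathbb E\sum_a\partial_aH_w(S)\,Y_a\prod_{b\ne a}(1+Z_b).\tag{10}$$

Fix a linear functional $\mathcal L$ on $\mathcal A$ of norm one. For every $v\in\mathcal A$ and every set $I$ of indices,

$$\Big\|\mathcal L\Big(v\prod_{b\in I}(1+Z_b)\Big)\Big\|_{L^p}\le\|v\|\,(1+pC_0^2\rho^2)^{|I|/2}.\tag{11}$$

To prove this we use Rio's inequality [Ri, Proposition 2.1]: if $\mathbb E[\beta\mid\alpha]=0$, then $\|\alpha+\beta\|_{L^p}^2\le\|\alpha\|_{L^p}^2+(p-1)\|\beta\|_{L^p}^2$. Argue by induction on $|I|$. When a factor $1+Z_b$ is appended to a product $\Pi$, take $\alpha=\mathcal L(v\Pi)$ and $\beta=\mathcal L(vZ_b\Pi)$. Bound $\beta$ by conditioning on $Z_b$ and applying the induction hypothesis to $vZ_b$. This gives (11).

Since $pm\rho^2\le C$, the right side of (11) is at most $C\|v\|$. Apply it conditionally on $S_a$, with $v=Y_a$:

$$\Big\|\max_a\Big|\mathcal L\Big(Y_a\prod_{b\ne a}(1+Z_b)\Big)\Big|\Big\|_{L^p}\le Cm^{1/p}\eta\le C\eta .$$

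By Cauchy–Schwarz and (8), $\mathcal L$ applied to (10) has modulus at most $C\eta$. Take the supremum over $\mathcal L$ and integrate in $\theta$ to obtain (9).

**Step 3: regularity.** Let $\pi_b(\cdot\mid w)$ be the density of $N_w(S_b)$, so that

$$f(w)=\int H(y)\prod_b\pi_b(y_b\mid w)\,dy .$$

Fix $w$ and set

$$U_b(s,x)=\Omega(Q(s,x)-b/p)-\Omega(s-b/p).$$

The substitution $y=N_w(s)$ turns $\pi_b(y\mid w+x)\,dy$ into $(\omega_b(s)+\partial_sU_b(s,x))\,ds$. Lemma 5 and (7) give

$$\|U_b(s,\cdot)\|_{\rho_0}\le\omega_b(s),\qquad\|\partial_sU_b(s,\cdot)\|_{\rho_0}\le2\omega_b(s).\tag{12}$$

For the second bound, note that $\omega_b(Q)\,\partial_sQ$ has norm at most $3\omega_b(s)$ and constant term $\omega_b(s)$.

Neither series in (12) has a constant term, so $U$ is admissible at radius $\rho$. By dominated convergence, $f(w+\cdot)=\mathcal M(U)$. Applying (9) with $\tilde U=0$ gives

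$$\|f(w+\cdot)-f(w)\|_\rho\le C\rho .$$

In particular $f$ is $C$-Lipschitz, and the vector case is proved.

In the matrix case, define

$$\Psi(w,h)=\int H(y)\prod_b\big(\pi_b(y_b\mid w)+D_w\pi_b(y_b\mid w)[h]\big)\,dy .$$

Then $\Psi(w,\cdot)=\mathcal M(U^{\rm lin})$, where $U_b^{\rm lin}$ is the linear part of $U_b$. The two norms agree on linear forms, so $U^{\rm lin}$ is admissible in the $\flat$-algebra. Thus (9) gives $|\Psi_r|_\flat\le C\rho^{1-r}$.

Finally, use the same substitution at the base point $w$. In the $\sharp$-algebra on $V\oplus V$, the functions $f(w+x+h)$ and $\Psi(w+x,h)$ are obtained by applying $\mathcal M$ to the families

$$U_b(s,x+h)\qquad\text{and}\qquad U_b(s,x)+D_xU_b(s,x)[h].$$

By (3) and (12), both families are admissible. They agree in degrees at most one, so their difference has norm at most $C\rho^2\omega_b(s)$. Now (9) gives $|\mathcal E_r|_\sharp\le C\rho^{2-r}$. ∎

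## 4. Gaussian approximation for regular functions

We use three standard inequalities [T1, Chapters 4–6]. Let $A_j$ be Hermitian of size $D$, put $v^2=\|\sum A_j^2\|$, and let $g_j$ be independent standard Gaussians or signs. Then

$$\mathbb E\Big\|\sum g_jA_j\Big\|\le v\sqrt{2\log 2D},\qquad\mathbb P\Big(\Big\|\sum g_jA_j\Big\|>u\Big)\le2De^{-u^2/2v^2}.\tag{13}$$

For independent centered $X_i\in V$ with $\|X_i\|\le R$, the matrix Bernstein and Chernoff inequalities give

$$\mathbb E\Big\|\sum X_i\Big\|\le C(\sigma\sqrt p+Rp),\qquad\mathbb E\Big\|\sum X_i^2\Big\|\le C(\sigma^2+R^2p).\tag{14}$$

Let $\delta_\rho(X,G)$ be the supremum of $|\mathbb Ef(X)-\mathbb Ef(G)|$ over all $\rho$-regular $f$.

**Lemma 7.** Let $X=A+\sum_iX_i$ with independent centered summands satisfying $\|X_i\|\le\rho/10$, and let $G$ be its Gaussian counterpart. Let $X_i'$ be independent copies, and put

$$M_i=\max(\|X_i\|,\|X_i'\|),\qquad\Gamma_j=\mathbb E\Big\|\sum_iM_i^jX_i^2\Big\|.$$

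Then $\delta_\rho(X,G)\le C\rho^{-1}(\sqrt{p\Gamma_2}+\Gamma_1)$. In the vector case $\Gamma_1$ can be omitted.

*Proof.* Take $G$ independent of all the summands and their copies. Let $W=A+\sqrt t(X-A)+\sqrt{1-t}(G-A)$. Gaussian integration by parts gives

$$2\frac d{dt}\mathbb Ef(W)=\sum_i\mathbb E\big(t^{-1/2}Df(W)[X_i]-D^2f(W)[X_i',X_i']\big).$$

In the first term, replace $X_i$ by $X_i'$ everywhere and subtract the centered quantity $t^{-1/2}Df(W-\sqrt tX_i)[X_i']$. The term becomes $\int_0^1\mathbb ED^2f(W+h_i)[X_i',X_i']\,du$, where

$$h_i=h_i(X_i'),\qquad h_i(x)=\sqrt t\,(ux-X_i).$$

Hence

$$2\frac d{dt}\mathbb Ef(W)=\int_0^1\!\!\int_0^1\sum_i\mathbb E\,D^3f(W+vh_i)[X_i',X_i',h_i]\,du\,dv.\tag{15}$$

Fix $t,u,v$ and write $f(W+x+h)=\Psi(W+x,h)+\mathcal E(x,h)$. In (15), take the first derivative in the variable $x$ and the other two in $h$. We bound the two contributions separately.

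*The contribution of $\mathcal E$.* Sum the bounds on $\mathcal E_r$ and average the corresponding states. This gives one state $\nu$, depending on $W$ but not on $i$, such that

$$\Big|\sum_{r\ge2}\mathcal E_r(z)\Big|\le2|z|_\nu^2\qquad\text{for }\|z\|\le\rho/2 .$$

Assume $M_i>0$, since otherwise the term vanishes. Take

$$z=\zeta_1X_i'\oplus(vh_i+\zeta_2X_i'+\zeta_3h_i),\qquad|\zeta_j|\le a:=\frac{\rho}{10M_i}.$$

Since $a\ge1$, we have $\|z\|\le\rho/2$ and $|z|_\nu^2\le Ca^2\operatorname{tr}\bar\nu(X_i^2+X_i'^2)$. Here the state $\bar\nu$ is the sum of the two diagonal blocks of $\nu$.

By Cauchy's estimate, the mixed derivative in $\zeta_1,\zeta_2,\zeta_3$ at zero has modulus at most $C\rho^{-1}M_i\operatorname{tr}\bar\nu(X_i^2+X_i'^2)$. The sum over $i$ is at most $C\rho^{-1}\|\sum_iM_i(X_i^2+X_i'^2)\|$, whose expectation is at most $C\rho^{-1}\Gamma_1$. In the vector case this contribution is zero.

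*The contribution of $\Psi$.* As in [CCKK], we use the Gaussian part of $W$ to lower the order of differentiation. Condition on $(X_i)_i$. Let $\mu_i$ be the law of $X_i'$, and let $(e_{ij})_j$ be an orthonormal basis of the linear functions in $L^2(\mu_i)$. Then $x=\sum_je_{ij}(x)A_{ij}$ holds $\mu_i$-almost surely for some $A_{ij}\in V$. We can realize $G=A+\sum_{i,j}g_{ij}A_{ij}$ with independent standard Gaussians $g_{ij}$.

Put $\Phi_i(x,w)=D_h^2\Psi(w,vh_i(x))[x,h_i(x)]$. By regularity, this function and its $w$-derivative are bounded. The contribution equals

$$\sum_i\mathbb E\int D_w\Phi_i(x,W)[x]\,d\mu_i(x)=\frac1{\sqrt{1-t}}\,\mathbb E\sum_{i,j}g_{ij}\int e_{ij}(x)\Phi_i(x,W)\,d\mu_i(x).\tag{16}$$

A product $\prod_{k\le r}\operatorname{tr}(B_kh)$ in the expansion of $\Psi(W,\cdot)$ contributes $r(r-1)$ terms to $\Phi_i$. Each has the form

$$v^{r-2}\operatorname{tr}\big[(B_{k_1}\otimes\dots\otimes B_{k_r})\,\Xi_i(x)\big],\qquad\Xi_i(x)=x\otimes h_i(x)^{\otimes(r-1)}.$$

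So the sum inside the last expectation in (16) has modulus at most $\sum_{r\ge2}r^2\rho^{1-r}\|\mathcal G_r\|$, where

$$\mathcal G_r=\sum_{i,j}g_{ij}\int e_{ij}\,\Xi_i\,d\mu_i .$$

This is a Hermitian Gaussian series of size $d^r$. Bessel's inequality and $\|h_i\|\le\rho/5$ give

$$\sum_j\Big(\int e_{ij}\,\Xi_i\,d\mu_i\Big)^2\preceq\int\Xi_i^2\,d\mu_i\preceq(\rho/5)^{2r-4}\Big(\int\|h_i(x)\|^2x^2\,d\mu_i\Big)\otimes I .$$

By (13), Jensen's inequality and $\|h_i\|\le2M_i$, the unconditional expectation satisfies

$$\mathbb E\|\mathcal G_r\|\le C\sqrt{rp\,\Gamma_2}\,(\rho/5)^{r-2}.$$

Summing over $r$ bounds this contribution by $C(1-t)^{-1/2}\rho^{-1}\sqrt{p\Gamma_2}$. Integrating (15) over $t$ finishes the proof. ∎

**Proposition 8.** Let $0<\rho\le1$. In (i) and (ii), $X=A+\sum_iX_i$ has independent centered summands and $G$ is its Gaussian counterpart.

(i) For $q$ as in Theorem 1, $\ \delta_\rho(X,G)\le C\big(p+\rho^{2-q}\sum_i\mathbb E\|X_i\|^q\big)$.

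(ii) If $\|X_i\|\le R$, then $\delta_\rho(X,G)\le C(p+Rp+R\sigma^2/\rho)$.

(iii) In the setting of Theorem 3, $\delta_\rho(X,G)\le\Delta/\rho$.

*Proof.* (i) Put $y=\rho^{2-q}\sum_i\mathbb E\|X_i\|^q$. Let $\bar X_i$ be the centered version of $X_i\mathbf 1\{\|X_i\|\le\rho/20\}$, and let $\bar X=A+\sum_i\bar X_i$. Take $(G,\bar G)$ jointly Gaussian with the mean and covariance of $(X,\bar X)$.

We have $\sum_i\mathbb E\|X_i\|^2\mathbf 1\{\|X_i\|>\rho/20\}\le Cy$. Symmetrization and (13) therefore give

$$\mathbb E\|X-\bar X\|+\mathbb E\|G-\bar G\|\le C\sqrt{py}.$$

For the truncated sum, $\Gamma_j\le2\sum_i\mathbb E\|\bar X_i\|^{2+j}\le C\rho^jy$ whenever $q\le2+j$. Regular functions are 1-Lipschitz, so Lemma 7 yields $\delta_\rho(X,G)\le C(\sqrt{py}+y)\le C(p+y)$.

(ii) Suppose $R>\rho/10$. The Lipschitz property, (13) and (14) give $\delta_\rho\le C(\sigma\sqrt p+Rp)$, and $\sigma\sqrt p\le p+10R\sigma^2/\rho$.

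Suppose instead $R\le\rho/10$. By (14), $\Gamma_j\le CR^j(\sigma^2+p)$. Lemma 7 then gives $\delta_\rho\le C(R/\rho)(p+\sigma^2)$, which suffices.

(iii) Use the same interpolation $W$. The Stein identity gives

$$\frac d{dt}\mathbb Ef(W)=\frac12\,\mathbb E\sum_{j,k}(\tau_{jk}-\Sigma_{jk})\,\partial_{jk}f(W).$$

Also $\sum_{j,k}|\partial_{jk}f|\le2|\Psi_2|_\flat\le2/\rho$. ∎

## 5. Proofs of Theorems 1–3

Theorem 6(a) gives, for $J\le e^p$,

$$W_1(T(X),T(G))\le C\big(p+\delta_{\rho_1}(X,G)\big).\tag{17}$$

Now let $\sigma^2=\|\mathbb E(G-A)^2\|$. Suppose that $K\ge\|A\|+2\sigma\sqrt p$ is a positive integer with $K^2\le e^p$. Integrating the tail bound in (13) gives $\mathbb E(\|G\|-K)_+\le\sigma e^{-p}\le1$. Applying (17) to $T(w)=\|w\|$, we get

$$\mathbb E(\|X\|-K)_+\le C\big(p+\delta_{\rho_1}(X,G)\big).$$

Since $\delta_{\rho_1}\le\delta_\rho$ for $\rho\le\rho_1$, Theorem 6(b) and duality yield

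$$\mathcal W(X,G)\le C\big(p+\delta_\rho(X,G)\big),\qquad\rho=\frac{\rho_1}{p\sqrt K}.\tag{18}$$

We apply (17) and (18) to $X/\varepsilon$ and $G/\varepsilon$. In Theorem 1 we may assume $B=1$.

**Parts (a).** Put $L=1$ in Theorems 1 and 3, and $\ell=\log(2d/\Delta)$ in Theorem 3. Take $p=\lceil20\ell\rceil$ and $K=\lceil3L\sqrt p/\varepsilon\rceil$, with $\varepsilon$ as below. In each case $1\le L\sqrt p/\varepsilon\le\sqrt p\,e^\ell$. So the conditions for (18) hold, and $\rho^{-1}\le Cp^{5/4}(L/\varepsilon)^{1/2}$.

- For Theorem 1, take $\varepsilon=p^{3/10}n^{-(q-2)/(3q-2)}$. Then $\rho^{2-q}\varepsilon^{-q}n^{1-q/2}\le Cp^{(4q-11)/5}\le Cp$.
- For Theorem 2, take $\varepsilon=(R\sigma^2)^{2/7}(L\sqrt p)^{1/7}$. Then $R\sigma^2\varepsilon^{-3}/\rho\le Cp$.
- For Theorem 3, take $\varepsilon=\Delta^{2/5}p^{1/10}$. Then $\Delta\varepsilon^{-2}/\rho\le Cp$.

Proposition 8 and (18) now give $\mathcal W(X,G)\le Cp\varepsilon$, with the additional term $CRp$ in Theorem 2. These are the stated bounds.

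**Parts (b).** Take $p=\lceil10\ell_J\rceil$. Use (17) and Proposition 8 with, respectively,

$$\varepsilon=(n^{1-q/2}/p)^{1/q},\qquad\varepsilon=(R\sigma^2/p)^{1/3},\qquad\varepsilon=(\Delta/p)^{1/2}.$$

**Theorem 2(c).** Let $T(w)=\max_k|\lambda_k(w)-\mathbb E\lambda_k(G)|$, a rank statistic of size $2d$. By Weyl's inequality, each $\lambda_k(G)$ is a $\sigma_*$-Lipschitz function of a standard Gaussian vector. Gaussian concentration gives $\mathbb ET(G)\le\sigma_*\sqrt{2\log2d}$. Part (b) then bounds $\mathbb ET(X)$. Finally, $\max_k|\lambda_k(X)-\lambda_k(G)|\le T(X)+T(G)$.

**Theorem 3(c).** Take $p=\lceil10\log2d\rceil$ and $f(w)=\varepsilon\tilde\lambda_k(w/\varepsilon)$. By (5) and Lemma 5, $|f-\lambda_k|\le3p\varepsilon$ and $\sum_{i,j}|\partial_{ij}f|\le C/\varepsilon$.

Since $f(w+s\mathbf 1)=f(w)+s$, the rows of the Hessian sum to zero. If $E$ is the difference of the two covariance matrices, it follows that

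$$\Big|\sum_{i,j}E_{ij}\,\partial_{ij}f\Big|=\frac12\Big|\sum_{i,j}(E_{ii}+E_{jj}-2E_{ij})\,\partial_{ij}f\Big|\le\frac{C\gamma}\varepsilon .$$

Gaussian interpolation, as in [Ch], bounds the left side of (1) by $C(p\varepsilon+\gamma/\varepsilon)$. Optimize over $\varepsilon$. ∎

## 6. Proof of Theorem 4

The construction is in the spirit of the lattice obstruction in [Zh]. Let $d\ge2$ be a power of two and let $\mathsf H$ be the Sylvester–Hadamard matrix. It is symmetric with entries $\pm1$, has trace zero, and satisfies $\mathsf H^2=dI$. Put $a=(k/d)_{k\le d}$ and

$$G=\eta a+g/d,$$

where $\eta\sim N(0,1)$ and $g\sim N(0,I_d)$ are independent.

Given $\eta$ with $|\eta|\ge1/2$, the coordinates of $G$ are independent and their densities sum to at most $3d$. A union bound over permutations gives, for all $y\in\mathbb R^d$ and $\theta>0$,

$$\mathbb P\big(\|\lambda(G)-y\|\le2\theta/d\ \big|\ \eta\big)\le\prod_j\sum_k\mathbb P\big(|G_k-y_j|\le2\theta/d\ \big|\ \eta\big)\le(12\theta)^d.$$

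Suppose that, with probability at least $3/4$, $X$ lies within $\theta/d$ of a finite set $\mathcal S$ satisfying $|\mathcal S|(12\theta)^d\le1/10$. Since $\mathbb P(|\eta|<1/2)<0.4$, the vector $\lambda(G)$ is within $2\theta/d$ of $\lambda(\mathcal S)$ with probability at most $1/2$. Under any coupling, the sorted vectors therefore differ by more than $\theta/d$ with probability at least $1/4$. Hence

$$\mathcal W(X,G)\ge\theta/(4d).\tag{19}$$

**(a)** Let $d$ be the least power of two with $d\ge n^{(q-2)/(3q-2)}$. Then $d\le2n^{1/3}\le n$. Put

$$\xi_i=r_ia+\sqrt n\,d^{-3/2}\,\beta_i\mathsf H_{I_i}.$$

Here $r_i$ is a random sign, $\mathsf H_{I_i}$ is a uniformly random column of $\mathsf H$, and $\beta_i$ equals $\pm1$ with probability $d/(2n)$ each and $0$ otherwise. All these variables are independent.

The covariance of $\xi_i$ is $aa^{\mathsf T}+d^{-2}I$, which is that of $G$. The norm of the second summand has $q$-th moment $n^{(q-2)/2}d^{-(3q-2)/2}\le1$, so $\mathbb E\|\xi_i\|^q\le2^q$. Moreover

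$$X=n^{-1/2}\Big(\sum_ir_i\Big)a+d^{-3/2}\mathsf Hz,\qquad z\in\mathbb Z^d,\quad\mathbb E\|z\|_1\le d.$$

With probability at least $3/4$ we have $\|z\|_1\le4d$. On this event $X$ takes at most $(n+1)64^d\le C_q^d$ values. So (19) holds with $\theta$ depending only on $q$.

**(b)** The matrix $\Pi=(I+\mathsf H/\sqrt d)/2$ is an orthogonal projection of rank $d/2$. Let $X=\eta a+\sqrt2\,\Pi g/d$. Its covariance differs from that of $G$ by $d^{-5/2}\mathsf H$.

With probability at least $3/4$, $|\eta|\le3$ and $\|\Pi g\|_2\le2\sqrt d$. For $0<\theta<1$, the ball of radius $2\sqrt d$ in the range of $\Pi$ is covered by $(C/\theta)^{d/2}$ Euclidean balls of radius $\theta\sqrt d$. By a volume estimate, each of these is covered by $C^d$ cubes of side $\theta/2$.

Discretizing $\eta$ as well, we obtain a set $\mathcal S$ with $|\mathcal S|\le C^d\theta^{-d/2-1}$ such that $X$ is within $\theta/d$ of $\mathcal S$ on this event. For $d\ge4$ we have $|\mathcal S|(12\theta)^d\le(C\theta^{1/4})^d$. So (19) holds with a small absolute $\theta$, and $1/d=\Delta^{2/5}$. ∎
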